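\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Maj}{{\sf Maj}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Majority in Bounded Width Requires\\ Polynomially Many Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\em Multi-pass branching programs} scan their input repeatedly in a fixed order. By Barrington's theorem, five states and polynomially many passes suffice to compute the majority of $n$ bits. The known lower bounds for general constant width stop at $\Omega(\log n)$ passes. In this paper, we close this exponential gap: we prove that for every constant $w$, a width-$w$ program for majority needs $\Omega(n^{1/(2w-2)}/\log^2 n)$ passes. The bound holds for randomized programs, and even if the memory between passes is unlimited. We also show that $p$ passes of constant width $w$ can detect the bias $\delta$ of a coin from $n$ tosses only if $1/\delta=O((p\log^2 n)^{w-1})$. This extends the coin theorem of Brody and Verbin to many passes, with polynomial dependence on their number.

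More generally, we prove that the level-$k$ Fourier coefficients of such a program have $\ell_1$ norm at most $(2p\log n)^{O(k)}$ for every $k$, where the constant in the exponent depends on $w$. This is a multi-pass version of a theorem of Chattopadhyay, Hatami, Reingold and Tal. As a consequence, with $n^{o(1)}$ passes a constant-width program agrees with majority on at most a $1/2+n^{-1/4+o(1)}$ fraction of the inputs.
\end{abstract}

\section{Introduction}

{\em Bounded-width branching programs} model computation with a constant amount of memory. Such a program has $w$ states, where $w$ is its {\em width}. At each step it reads one input bit and changes its state by a rule that may depend on the step. The number of steps is its {\em length}. One of the oldest questions about this model is how well it can count. Borodin, Dolev, Fich and Paul \cite{BDFP86} conjectured that the majority function $\Maj_n$ needs superpolynomial length in constant width. Barrington \cite{Bar89} refuted this by showing that width five and polynomial length suffice for all of ${\sf NC}^1$. The best lower bound valid for every constant width is $\Omega(n\log n)$, due to Alon and Maass \cite{AM88} and Babai et al.\ \cite{BPRS90}; see also \cite{LRT22}.

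{\em Multi-pass programs} are those that read $x_1,\ldots,x_n$ in the same order $p$ times. They are known as $p$-OBDDs in the branching program literature \cite{BSSW98}, and they are the non-uniform model of $p$-pass streaming algorithms with $\log w$ bits of memory. A pass can simulate a step of an arbitrary program, so width five and $n^{O(1)}$ passes suffice for majority. In the other direction, two-party communication arguments give $p\log w=\Omega(\log n)$ for deterministic programs. They cannot give more, since one party can send its count. Braverman, Garg and Woodruff \cite{BGW20} proved that one pass needs $\Omega(\log n)$ bits of memory even on uniformly random inputs, and Braverman et al.\ \cite{BGL24} extended this to $\Omega((\log n)/p)$ bits for $p$ passes. All these bounds become trivial when $p$ exceeds a constant multiple of $\log n$. To our knowledge, it has remained open whether constant width and, say, $\log^2 n$ passes suffice for majority.

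The {\em coin problem} is a statistical form of the same question. A program sees $n$ independent tosses of a coin and must decide which way the coin is biased. Brody and Verbin \cite{BV10} showed that one pass of width $w$ cannot detect a bias below $(\log n)^{-O(w)}$, and Steinberger \cite{Ste13} determined the exponent to be $w-2$. One can simulate $p$ forward passes by one pass of width $w^{wp}$. The resulting bound is doubly exponential in $p$, and says nothing about $\log\log n$ passes.

In this paper, we prove bounds for both problems that are polynomial in the number of passes.

\subsection{Our results}

We work with a generous model (Definition \ref{def:program}). Each pass may run forwards or backwards, and it may be chosen using the results of all earlier passes. Only the memory {\em during} a pass is limited. Inputs are in $\{-1,1\}^n$ with $n\ge2$, and $n$ is odd whenever we speak of $\Maj_n$. We assume $w\geq 2$, and $C$ denotes a sufficiently large absolute constant. Our main result is the following.

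\begin{theorem}\label{thm:majority}
If a randomized $p$-pass program of width $w$ computes $\Maj_n$ with error at most $1/3$ on every input, then
$$p\ \geq\ \frac{n^{1/(2w-2)}}{C\cdot 10^w\log^2 n}.$$
\end{theorem}

Together with \cite{Bar89}, this shows that the number of passes needed for majority is $n^{\Theta(1)}$ for every constant $w\geq5$. In terms of length, a constant-width program for majority that reads its variables cyclically has length $n^{1+\Omega(1)}$. We stress that the theorem does not cover programs whose passes use unrelated orders.

Next, we consider the coin problem. Let $\E_\theta$ denote expectation over $n$ independent $\pm1$ bits of mean $\theta$.

\begin{theorem}\label{thm:coin}
Let $f$ be the acceptance probability of a randomized $p$-pass program of width $w$, and let $0\le\delta\leq 1/2$. Then
$$|\E_{\delta}[f]-\E_{-\delta}[f]|\ \leq\ \delta\cdot\big(C\cdot 10^w p\log^2 n\big)^{w-1}.$$
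\end{theorem}

The polynomial dependence on $p$ is necessary: in width five, $\delta^{-O(1)}$ passes can take the majority of $O(1/\delta^2)$ tosses. Hence, for constant $w\geq 5$ and $C/\sqrt n\leq\delta\leq(\log n)^{-4w}$, solving the coin problem takes $\delta^{-\Theta(1)}$ passes.

Both theorems follow from a bound on the correlation of a program with sums of independent random variables. That bound extends to all levels of the Fourier spectrum. Write $\chi_A=\prod_{i\in A}x_i$ and $\widehat f(A)=\E_0[f\chi_A]$, and let $L_{1,k}(f)=\sum_{|A|=k}|\widehat f(A)|$.

\begin{theorem}\label{thm:fourier}
Let $f$ be the acceptance probability of a randomized $p$-pass program of width $w$. Then for every $k\geq1$,
$$L_{1,k}(f)\ \leq\ \big(2^w p\log n\big)^{Cwk}.$$
\end{theorem}

As a corollary, majority is hard on average:

\begin{corollary}\label{cor:average}
On a uniformly random input, a randomized $p$-pass program of width $w$ computes $\Maj_n$ correctly with probability at most $\frac12+(2^wp\log n)^{O(w)}\cdot n^{-1/4}$.
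\end{corollary}

Finally, for {\em permutation programs}, such as Barrington's, the exponent does not deteriorate with the width.

\begin{theorem}\label{thm:perm}
If a randomized $p$-pass permutation program of width $w$ computes $\Maj_n$ with error at most $1/3$ on every input, then $p=\Omega\big(\sqrt n/(9^w w\log w)\big)$. In particular, $p=\Omega(n^{1/3})$ for all $w\leq\frac1{20}\log n$.
\end{theorem}

The proofs run all the passes side by side. The combined automaton has exponentially many states, but the permutations it performs have order at most $3^w$, however many passes there are. We show that conditioning a product of independent group elements on its value changes the distributions of the factors by a total amount that depends only on the orders of elements and on the probability of that value (Lemma \ref{lem:group}). This settles the case of permutation programs.

The difficulty in general is that different passes may merge their states at different scales, so that no single block length suits all of them. We therefore use all dyadic scales. In each interval we reveal what every pass does up to its first merge and from its last merge onwards. By the group lemma, this says little about the count in the interval. Once it is revealed for all intervals of one length, every pass has effectively one state fewer, and we can use induction.

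\paragraph*{Related work on read-once programs.}
Reingold, Steinke and Vadhan \cite{RSV13} bounded $L_{1,k}$ for regular one-pass programs; Lee, Pyne and Vadhan \cite{LPV22} later sharpened their bound. General one-pass programs were treated by Steinke, Vadhan and Wan \cite{SVW17} for width three, and by Chattopadhyay, Hatami, Reingold and Tal \cite{CHRT18}, who proved $L_{1,k}\le O(\log n)^{wk}$. For $p=1$ these results are quantitatively stronger than ours.

Several of our steps have precedents. Induction on the width by way of merging states is from \cite{BV10,Ste13}. Those proofs first replace the program by an optimal one of a special form, a step we do not know how to carry out for many passes at once. Cutting a word at the first and last drop in rank is standard in semigroup theory, as in the study of factorization forests \cite{Sim90}. Telescoping potentials were used for regular programs by Braverman et al.\ \cite{BRRY14}, and information-theoretic chain rules were used for the coin problem in \cite{BGW20,BGL24}. The passage from low to very high Fourier levels at the end of Section \ref{sec:growth} follows \cite{RSV13}.

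\section{Preliminaries}

In this section, we define the models and prove two elementary inequalities. We write $\log$ for the binary logarithm and $\ln$ for the natural one. Let $T_w$ be the set of all maps $[w]\to[w]$ and $S_w\subseteq T_w$ the symmetric group. Maps are composed from left to right, so $ab$ means ``first $a$, then $b$''. A map in $T_w\setminus S_w$ is {\em singular}. All random variables take finitely many values, and we discard values of probability zero.

\begin{defn}[Multi-pass programs]\label{def:program}
A {\em pass} of width $w$ consists of a start state, a direction, and maps $a_i(1),a_i(-1)\in T_w$ for $i\in[n]$. Its result on $x$ is the image of the start state under $a_1(x_1)\cdots a_n(x_n)$ for a forward pass, and under $a_n(x_n)\cdots a_1(x_1)$ for a backward pass.

A {\em $p$-pass program} of width $w$ is a complete $w$-ary tree of depth $p$ with a pass at each inner node and a verdict (accept or reject) at each leaf. The input is routed from the root to a leaf according to the results of the passes. It is a {\em permutation program} if all its maps lie in $S_w$. A {\em randomized} program is a probability distribution over programs.
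\end{defn}

Our induction treats whole blocks of the input as single letters, so we need arbitrary alphabets and distributions.

\begin{defn}[Systems]
A {\em system} of $p$ tracks and width $w$ on $m$ positions consists of independent random variables $X_1,\ldots,X_m$, a direction for each track $j\in[p]$, and maps $a_{j,i}(X_i)\in T_w$, where $a_{j,i}(X_i)$ is a function of $X_i$ alone. For an interval $I\subseteq[m]$, let $Y_j(I)$ be the product of the maps $a_{j,i}(X_i)$, $i\in I$, in the direction of track $j$. Let $Y(I)=(Y_1(I),\ldots,Y_p(I))$. We call $Y=Y([m])$ the {\em outcome} of the system.
\end{defn}

\begin{defn}[Weights]
{\em Weights} are real random variables $s_i=s_i(X_i)$ with $\E[s_i]=0$ and $|s_i|\leq1$. We write $S_I=\sum_{i\in I}s_i$, and $S$ for the sum of all the weights.
\end{defn}

\subsection{Preliminary observations about systems}

A system can be padded with positions that have identity maps and zero weights. If its positions are cut into consecutive intervals $I_1,\ldots,I_r$, then $Y$ is a function of $Y(I_1),\ldots,Y(I_r)$. Moreover, the blocks $X_{I_t}=(X_i)_{i\in I_t}$ with the maps $Y_j(I_t)$ form a system on $r$ positions with the same outcome. Programs are related to systems as follows.

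\begin{obs}\label{obs:leaf}
Let the input bits be independent, and fix one of the $w^p$ leaves of a $p$-pass program. The passes on the path to this leaf form a system of $p$ tracks, and the event that the input reaches the leaf is determined by the outcome of this system.
\end{obs}

\subsection{Two inequalities}

\begin{lemma}\label{lem:hellinger}
Let $r\geq0$ be a random variable with mean one and let $r'$ be an independent copy. Then $\E[(\sqrt r-\sqrt{r'})^2]\leq 2\,\E[r\ln r]$.
\end{lemma}
\begin{proof}
The left side equals $2(1-(\E\sqrt r)^2)$. Let $D=\E[r\ln r]$. Jensen's inequality for the probability measure with density $r$ gives $\E\sqrt r\geq e^{-D/2}$. Hence $(\E\sqrt r)^2\geq 1-D$.
\end{proof}

The next lemma bounds an alternating sum around a cycle by {\em squares} of differences.

\begin{lemma}\label{lem:cycle}
Let $q_1,\ldots,q_{2\ell}\geq0$ satisfy $q_1q_3\cdots q_{2\ell-1}=q_2q_4\cdots q_{2\ell}$, and let $q_{2\ell+1}=q_1$. Then
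$$\Big|\sum_{t=1}^{2\ell}(-1)^tq_t\Big|\ \leq\ \frac{\ell^2}{2}\sum_{t=1}^{2\ell}\big(\sqrt{q_t}-\sqrt{q_{t+1}}\big)^2.$$
\end{lemma}
\begin{proof}
Let $a$ and $b$ be the smallest and largest of the $q_t$, and let $\Delta=\sqrt b-\sqrt a$. The odd-indexed and the even-indexed terms have the same geometric mean $g$. We claim that the arithmetic mean $A$ of either family lies in $[g,g+\Delta^2]$.

The lower bound is the AM--GM inequality. If $a=0$, then $g=0$ and $A\leq b=\Delta^2$. If $a>0$, we use an estimate of Shisha and Mond \cite{SM67}. Every $q\in[a,b]$ satisfies $q+ab/q\leq a+b$. Averaging gives $A+ab/H\leq a+b$, where $H\le g$ is the harmonic mean of the family. Therefore
$$A-g\leq A-H\leq a+b-(H+ab/H)\leq a+b-2\sqrt{ab}=\Delta^2.$$

By the claim, the left side of the lemma is at most $\ell\Delta^2$. Going once around the cycle gives $\sum_t|\sqrt{q_t}-\sqrt{q_{t+1}}|\geq2\Delta$. By Cauchy--Schwarz, the sum of squares is at least $2\Delta^2/\ell$.
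\end{proof}

\section{Lower Bounds for Majority and the Coin Problem}

We first treat products in a group. We then reduce general systems to this case by induction on the width, and finally return to programs.

\subsection{Conditioning on a Product in a Group}

The bound in the following lemma involves neither the number of factors nor the size of the group.

\begin{lemma}\label{lem:group}
Let $G$ be a finite group whose elements have order at most $L$. Let $X_1,\ldots,X_m$ be independent, let $g_i(X_i)\in G$, and suppose the event $\Gamma=\{g_1(X_1)\cdots g_m(X_m)=\gamma\}$ has probability $\mu>0$. Then for all real functions $s_i(X_i)$ with $|s_i|\leq1$,
$$\sum_{i=1}^m\big|\E[s_i\mid\Gamma]-\E[s_i]\big|\ \leq\ 2L^2\ln(1/\mu).$$
\end{lemma}

\begin{proof}
Let $Z_i=g_1(X_1)\cdots g_i(X_i)$, with $Z_0$ the identity. For $v\in G$ define
$$\pi_i(v)=\Pr[Z_i=v],\qquad \rho_i(v)=\Pr[v\,g_{i+1}(X_{i+1})\cdots g_m(X_m)=\gamma].$$
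On $\Gamma$, all the numbers $\pi_i(Z_i)$ and $\rho_i(Z_i)$ are positive. Put
$$\alpha_i=\E\Big[\ln\frac{\rho_i(Z_i)}{\rho_{i-1}(Z_{i-1})}\ \Big|\ \Gamma\Big],\qquad
\beta_i=\E\Big[\ln\frac{\pi_{i-1}(Z_{i-1})}{\pi_i(Z_i)}\ \Big|\ \Gamma\Big].$$
On $\Gamma$ we have $\rho_m(Z_m)=\pi_0(Z_0)=1$ and $\rho_0(Z_0)=\pi_m(Z_m)=\mu$. So both sums telescope:
\begin{equation}\label{eq:telescope}
\sum_i\alpha_i=\sum_i\beta_i=\ln(1/\mu).
\end{equation}

Fix $i$. For $v\in G$ and a value $\xi$ of $X_i$, let
$$q(v,\xi)=\pi_{i-1}(v)\,\rho_i(v\,g_i(\xi))/\mu,\qquad F(\xi)=\sum_{v\in G}q(v,\xi).$$
Then $\Pr[Z_{i-1}=v,\ X_i=\xi\mid\Gamma]=q(v,\xi)\Pr[X_i=\xi]$. Thus $F$ is the density of the conditional law of $X_i$ with respect to its original law. For two values $\xi,\xi'$ write $g=g_i(\xi)$ and $g'=g_i(\xi')$, and define
\begin{align*}
A(\xi,\xi')&=\sum_{v\in G}\Big(\sqrt{q(v,\xi)}-\sqrt{q(v,\xi')}\Big)^2,\\
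B(\xi,\xi')&=\sum_{u\in G}\Big(\sqrt{q(ug^{-1},\xi)}-\sqrt{q(ug'^{-1},\xi')}\Big)^2.
\end{align*}

\begin{claim}\label{claim:energy}
If $\xi,\xi'$ are independent copies of $X_i$, then $\E[A]\leq2\alpha_i$ and $\E[B]\leq2\beta_i$.
\end{claim}

\noindent\textit{Proof of Claim \ref{claim:energy}}: For fixed $v$, the mean of $q(v,\xi)$ is $c(v)=\pi_{i-1}(v)\rho_{i-1}(v)/\mu$. Terms with $c(v)=0$ vanish. Otherwise $q(v,\xi)=c(v)r_v(\xi)$, where $r_v(\xi)=\rho_i(vg)/\rho_{i-1}(v)$ has mean one. By Lemma \ref{lem:hellinger},
$$\E[A]\leq2\sum_vc(v)\,\E[r_v\ln r_v]=2\alpha_i.$$
Similarly, for fixed $u$ the mean of $q(ug^{-1},\xi)$ is $c'(u)=\pi_i(u)\rho_i(u)/\mu$. If $c'(u)>0$, then $q(ug^{-1},\xi)=c'(u)r'_u(\xi)$, where $r'_u(\xi)=\pi_{i-1}(ug^{-1})/\pi_i(u)$ has mean one. Hence $\E[B]\leq 2\sum_uc'(u)\,\E[r'_u\ln r'_u]=2\beta_i$. \hfill$\square$

\begin{claim}\label{claim:cycles}
$|F(\xi)-F(\xi')|\leq\frac{L^2}{2}\big(A(\xi,\xi')+B(\xi,\xi')\big)$ for all $\xi,\xi'$.
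\end{claim}

\noindent\textit{Proof of Claim \ref{claim:cycles}}: Let $\ell\le L$ be the order of $gg'^{-1}$. Right multiplication by $gg'^{-1}$ splits $G$ into cycles $v_1,\ldots,v_\ell$, indexed modulo $\ell$. On such a cycle put $u_t=v_tg=v_{t+1}g'$, and consider the cyclic sequence
$$q(v_1,\xi'),\ q(v_1,\xi),\ q(v_2,\xi'),\ q(v_2,\xi),\ \ldots,\ q(v_\ell,\xi'),\ q(v_\ell,\xi).$$
The product of its odd-indexed terms and the product of its even-indexed terms both equal $\prod_t\big(\pi_{i-1}(v_t)\rho_i(u_t)/\mu\big)$. So Lemma \ref{lem:cycle} applies. The adjacent pair $q(v_t,\xi'),q(v_t,\xi)$ contributes the term of $A$ indexed by $v_t$. The adjacent pair $q(v_t,\xi),q(v_{t+1},\xi')$ contributes the term of $B$ indexed by $u_t$. Over all cycles, each term of $A$ and of $B$ occurs once, and the alternating sums add up to $F(\xi)-F(\xi')$. \hfill$\square$

\medskip
Since $F$ has mean one, the two claims give
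$$\big|\E[s_i\mid\Gamma]-\E[s_i]\big|\leq\E|F(\xi)-1|\leq\E|F(\xi)-F(\xi')|\leq L^2(\alpha_i+\beta_i).$$
Summing over $i$ and using \eqref{eq:telescope} proves the lemma.
\end{proof}

We will apply Lemma \ref{lem:group} to direct powers of $S_w$. The order of any element of such a group divides ${\rm lcm}(1,\ldots,w)$, which is less than $3^w$ \cite{Han72}. So we may take $L^2=9^w$. Backward products are also covered, because $b_m\cdots b_1=\gamma$ is equivalent to $b_1^{-1}\cdots b_m^{-1}=\gamma^{-1}$.

\subsection{Boundaries of Intervals}

Throughout this subsection we fix a system of $p$ tracks and width $w\geq2$ on at most $n$ positions, together with weights.

\begin{defn}[Boundary]
Let $I$ be an interval and $j$ a track. Order the positions of $I$ in the direction of the track. If $a_{j,i}(X_i)$ is a permutation for every $i\in I$, let $\partial_j(I)=Y_j(I)$. Otherwise, let $\sigma$ and $\tau$ be the first and last positions of $I$ at which this map is singular. In that case $\partial_j(I)$ records
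\begin{enumerate}
\item the positions $\sigma$ and $\tau$ and the maps at these two positions,
\item the product of the permutations before $\sigma$ in $I$,
\item the product of the permutations after $\tau$ in $I$.
\end{enumerate}
The {\em boundary} of $I$ is the random variable $\partial(I)=(\partial_1(I),\ldots,\partial_p(I))$.
\end{defn}

Both $\partial(I)$ and $Y(I)$ take at most
\begin{equation}\label{eq:N}
N=(2n^2w^{4w})^p
\end{equation}
values. We need three properties of boundaries.

\begin{obs}\label{obs:compose}
If $I$ is the disjoint union of adjacent intervals $I_0$ and $I_1$, then $\partial(I)$ is a function of $\partial(I_0)$ and $\partial(I_1)$.
\end{obs}
\begin{proof}
Fix a track, and say it reads $I_0$ first. If neither part has a singular map, multiply the two permutations. If $I_0$ has one, the data for $\sigma$ are those of $I_0$. If only $I_1$ has one, they are those of $I_1$, with the initial product multiplied on the left by the permutation $\partial_j(I_0)$. The data for $\tau$ are found symmetrically.
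\end{proof}

The second property is that a boundary says little about the sum of the weights.

\begin{lemma}\label{lem:atom}
If $\Pr[\partial(I)=d]=\mu>0$, then $\big|\E[S_I\mid\partial(I)=d]\big|\leq2\cdot9^w\ln(1/\mu)$.
\end{lemma}
\begin{proof}
The event $\partial(I)=d$ imposes two kinds of conditions. Those of the first kind say that a certain track has a permutation, or a specified singular map, at a certain position. Together they form a product event $R=\bigcap_{i\in I}\{X_i\in R_i\}$. Conditioning on $X_i\in R_i$ changes the law of $X_i$ by $2(1-\Pr[X_i\in R_i])$ in $\ell_1$ norm. Since $\E[s_i]=0$,
$$\big|\E[S_I\mid R]\big|\leq\sum_{i\in I}2\big(1-\Pr[X_i\in R_i]\big)\leq2\ln(1/\Pr[R]).$$

Given $R$, the $X_i$ are still independent. The remaining conditions are at most $2p$ equations, each prescribing the product of the permutations of one track over a fixed subinterval. They amount to a single equation in $S_w^{2p}$: use one coordinate per equation, the identity outside its subinterval, and inverses for backward tracks. This equation has probability $\mu/\Pr[R]$ given $R$. By Lemma \ref{lem:group}, conditioning on it changes the mean of $S_I$ by at most $2\cdot9^w\ln(\Pr[R]/\mu)$. Adding the two bounds gives the lemma.
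\end{proof}

The third property is that fixing boundaries removes one state from every track simultaneously.

\begin{lemma}\label{lem:reduce}
Cut the positions into consecutive intervals $I_1,\ldots,I_m$, and condition on any values of $\partial(I_1),\ldots,\partial(I_m)$. Then the blocks $X_{I_1},\ldots,X_{I_m}$ are independent, and there is a system of $p$ tracks and width $w-1$ on these $m$ blocks whose outcome determines $Y$.
\end{lemma}
\begin{proof}
Independence holds because $\partial(I_t)$ depends only on $X_{I_t}$. Fix a track $j$ and order the blocks in its direction. Call a map {\em fixed} if the conditioning determines it. For a block with no singular map, $Y_j(I_t)$ is a fixed permutation. Let $J_1,\ldots,J_r$ be the other blocks, in order. If $r=0$, then $Y_j$ is fixed and we use a track of identity maps.

Otherwise, note that every singular map factors through $[w-1]$. In $J_t$, the product up to and including $\sigma$ is fixed and singular, and so is the product from $\tau$ onwards. If $\sigma<\tau$, factoring these two maps gives
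$$Y_j(J_t)=\phi_t\,b_t\,\psi_t,$$
where $\phi_t:[w]\to[w-1]$ and $\psi_t:[w-1]\to[w]$ are fixed, and $b_t\in T_{w-1}$ depends only on $X_{J_t}$. If $\sigma=\tau$, then $Y_j(J_t)$ is itself fixed and singular, so the same holds with $b_t$ the identity. Hence, for some fixed permutations $c_0,\ldots,c_r$,
$$Y_j=(c_0\phi_1)\cdot(b_1\psi_1c_1\phi_2)\cdots(b_{r-1}\psi_{r-1}c_{r-1}\phi_r)\,(b_r)\cdot(\psi_rc_r).$$
The two outer factors are fixed. The $r$ inner factors lie in $T_{w-1}$, and the $t$-th of them depends only on $X_{J_t}$. Take these, with the identity on all other blocks, as the new track $j$.
\end{proof}

\subsection{The Correlation Bound}

We now prove the main technical result. Its leading term is proportional to $\E[\varphi]$. This is what will let us sum over the exponentially many leaves of a program.

\begin{theorem}\label{thm:main}
Let $n=2^h\geq2$ and $0<\eps<1$, let $N$ be as in \eqref{eq:N}, and put
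$$\lambda=2\cdot9^w\ln(N/\eps),\qquad\Lambda=5h\lambda.$$
For every system of $p$ tracks and width $w$ on at most $n$ positions, all weights, and every function $\varphi=\varphi(Y)$ with values in $[0,1]$,
$$\big|\E[S\varphi]\big|\ \leq\ \Lambda^{w-1}\big(\E[\varphi]+n\eps\big).$$
\end{theorem}

\begin{proof}
Keep $\lambda$ and $\Lambda$ fixed. We prove by induction on $w'=1,\ldots,w$ that systems of width $w'$ satisfy the inequality with $\Lambda^{w'-1}$ in place of $\Lambda^{w-1}$. For $w'=1$ the outcome is constant, and $\E[S\varphi]=0$.

Let $w'\geq2$, and pad the system to exactly $n$ positions. For a dyadic interval $I$ define $V_I=\E[S_I\mid\partial(I)]$ if $|I|\geq2$, and $V_{\{i\}}=s_i$. If $I$ has halves $I_0$ and $I_1$, then
\begin{equation}\label{eq:tower}
\E[V_{I_0}+V_{I_1}\mid\partial(I)]=V_I.
\end{equation}
For $|I|=2$ this is the definition. For larger $I$, independence gives $V_{I_0}+V_{I_1}=\E[S_I\mid\partial(I_0),\partial(I_1)]$, and \eqref{eq:tower} follows from Observation \ref{obs:compose}. Put $U_I=V_{I_0}+V_{I_1}-V_I$. Telescoping over the dyadic tree,
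\begin{equation}\label{eq:decomp}
S=V_{[n]}+\sum_{l=1}^h\ \sum_{|I|=2^l}U_I,
\end{equation}
where the inner sum is over dyadic intervals.

Next, we truncate. Let $V'_I=V_I\cdot\one[|V_I|\leq\lambda]$; for singletons, $V'_I=V_I$. By Lemma \ref{lem:atom}, $|V_I|\leq\lambda$ whenever the value of $\partial(I)$ has probability at least $\eps/N$. The other values have total probability at most $\eps$, and always $|V_I|\leq|I|$. So $\E|V_I-V'_I|\leq|I|\eps$. In particular,
\begin{equation}\label{eq:root}
\big|\E[V_{[n]}\varphi]\big|\leq\lambda\,\E[\varphi]+n\eps.
\end{equation}
Define
$$U'_I=V'_{I_0}+V'_{I_1}-\E[V'_{I_0}+V'_{I_1}\mid\partial(I)].$$
Then $U'_I$ is a function of $X_I$ with $|U'_I|\leq4\lambda$ and $\E[U'_I\mid\partial(I)]=0$. By \eqref{eq:tower}, we also have $\E|U_I-U'_I|\leq2|I|\eps$.

Fix $l$ and condition on the tuple $D$ of the boundaries of all dyadic intervals of length $2^l$. By Lemma \ref{lem:reduce}, $\varphi$ is now a function of the outcome of a system of width $w'-1$ whose positions are these intervals. The variables $U'_I/(4\lambda)$ are weights for that system. By the induction hypothesis,
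$$\Big|\E\Big[\varphi\sum_{|I|=2^l}U'_I\ \Big|\ D\Big]\Big|\leq4\lambda\Lambda^{w'-2}\big(\E[\varphi\mid D]+n\eps\big).$$
Averaging over $D$ and undoing the truncation,
\begin{equation}\label{eq:level}
\Big|\E\Big[\varphi\sum_{|I|=2^l}U_I\Big]\Big|\leq4\lambda\Lambda^{w'-2}\big(\E[\varphi]+n\eps\big)+2n\eps.
\end{equation}
Substituting \eqref{eq:root} and \eqref{eq:level} into \eqref{eq:decomp} gives
$$\big|\E[S\varphi]\big|\leq4h\lambda\Lambda^{w'-2}\big(\E[\varphi]+n\eps\big)+\lambda\,\E[\varphi]+(2h+1)n\eps.$$
Since $\lambda\geq3$, both $\lambda$ and $2h+1$ are at most $h\lambda\Lambda^{w'-2}$. So the right side is at most $\Lambda^{w'-1}(\E[\varphi]+n\eps)$.
\end{proof}

\subsection{Lower Bounds for Multi-Pass Programs}

\begin{corollary}\label{cor:programs}
Let $x_1,\ldots,x_n$ be independent bits with any distributions, and let $S$ be a sum of weights $s_i(x_i)$. If $f$ is the acceptance probability of a randomized $p$-pass program of width $w$, then
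$$|\E[Sf]|\leq\big(C_0\cdot10^wp\log^2n\big)^{w-1},$$
where $C_0$ is an absolute constant. For permutation programs, $|\E[Sf]|\leq2\cdot9^wp\ln(w!)$.
\end{corollary}
\begin{proof}
By convexity we may assume that the program is deterministic. By padding we may assume that $n$ is a power of two. Take $\eps=w^{-p}/n$ and apply Theorem \ref{thm:main} to the indicator of each accepting leaf, using Observation \ref{obs:leaf}. The probabilities of the leaves add up to one, so
$$|\E[Sf]|\leq\Lambda^{w-1}(1+w^pn\eps)=2\Lambda^{w-1}.$$
Here $\ln(N/\eps)=O(p(\log n+w\log w))$, and so $\Lambda=O(10^wp\log^2n)$.

For a permutation program, let $Z\in S_w^p$ list the full permutations computed by the $p$ passes that are run on $x$. Then $f$ is a function of $Z$. A value $z$ determines a path in the tree, and the event $Z=z$ says exactly that the passes on this path compute $z$. By Lemma \ref{lem:group},
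$$|\E[Sf]|\leq\sum_z\Pr[Z=z]\cdot2\cdot9^w\ln\frac1{\Pr[Z=z]}\leq2\cdot9^w\ln\big((w!)^p\big),$$
since entropy is at most the logarithm of the number of values.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:majority} and \ref{thm:perm}]
Let $x$ be uniform and $S=\sum_ix_i$. We have $f\geq2/3$ when $S>0$ and $f\leq1/3$ when $S<0$. Therefore
$$\E[Sf]=\E[S(f-1/2)]\geq\E|S|/6=\Omega(\sqrt n).$$
Comparing this with the two bounds in Corollary \ref{cor:programs} gives the two theorems.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coin}]
Differentiating $\E_\theta[f]=\sum_xf(x)\prod_i\frac{1+\theta x_i}{2}$ gives
$$\frac{d}{d\theta}\E_\theta[f]=\frac{2}{1-\theta^2}\,\E_\theta\Big[f\cdot\sum_i\frac{x_i-\theta}{2}\Big].$$
The variables $(x_i-\theta)/2$ are weights for bits of mean $\theta$. So for $|\theta|\leq1/2$, Corollary \ref{cor:programs} bounds the absolute value of the derivative by $\frac83(C_0\cdot10^wp\log^2n)^{w-1}$. Integrate over $[-\delta,\delta]$.
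\end{proof}

\section{Fourier Growth and Average-Case Lower Bounds}

In this section the input is uniform on $\{-1,1\}^n$. Theorem \ref{thm:main} allows arbitrary weights on blocks, and we use this freedom to reach the higher Fourier levels. The contribution of the sets that split between the two halves of a block will serve as the weight of that block.

\subsection{Fourier Growth}\label{sec:growth}

Assume that $n=2^h$, and let $N$ be as in \eqref{eq:N}. Set
$$k_0=pw+h,\qquad Q=8Nn^{k_0},\qquad\eps=Q^{-(k_0+1)}.$$
Let $\Lambda$ be as in Theorem \ref{thm:main} for this $\eps$, and put $\Theta=\Lambda^{w-1}$ and $\kappa=5k_0h\Theta$. Since $\ln(N/\eps)\le(pwh)^{O(1)}$, we have
\begin{equation}\label{eq:kappa}
\kappa\leq(2^wp\log n)^{O(w)}.
\end{equation}
For a system of $p$ tracks and width $w$ on at most $n$ uniform bits, and an interval $I$ of its positions, define the random variable
$$M_k(I)=\sum_{A\subseteq I,\ |A|=k}\big|\E[\chi_A\mid Y(I)]\big|.$$
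We write $M_k$ when $I$ consists of all the positions.

\begin{lemma}\label{lem:levels}
For every such system and $1\leq k\leq k_0$, we have $\Pr[M_k>\kappa^{2k-1}]\leq Q^k\eps$.
\end{lemma}
\begin{proof}
We use induction on $k$. Padding with unread uniform bits does not change $M_k$, so assume that there are exactly $n$ positions. Fix a value $y$ of the outcome, let $\mu=\Pr[Y=y]$ and $\varphi=\one[Y=y]$, and write $M_k(y)$ for the value of $M_k$ on this event. Let $c_A$ be the sign of $\E[\chi_A\mid Y=y]$, and put $P=\sum_{|A|=k}c_A\chi_A$. Then $\mu M_k(y)=\E[P\varphi]$.

For $k=1$, Theorem \ref{thm:main} gives $\mu M_1(y)\leq\Theta(\mu+n\eps)$. So $M_1(y)\leq2\Theta\leq\kappa$ whenever $\mu\geq n\eps$. The other values $y$ have total probability at most $Nn\eps\leq Q\eps$.

Let $k\geq2$. Assign each $k$-set $A$ to the smallest dyadic interval $J$ containing it. Then $A$ meets both halves $J_0,J_1$ of $J$. Let $\nu_J$ be the number of sets assigned to $J$, so that $\sum_J\nu_J\leq n^k$. Let $P_J$ be the corresponding part of $P$, and put
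$$W_J=\E[P_J\mid Y(J_0),Y(J_1)].$$
The function $\varphi$ depends on the bits in $J$ only through $Y(J_0)$ and $Y(J_1)$, so $\E[P_J\varphi]=\E[W_J\varphi]$. Also $\E[W_J]=0$ and $|W_J|\leq\nu_J$. By independence of the halves,
$$|W_J|\leq\sum_{a=1}^{k-1}M_a(J_0)M_{k-a}(J_1).$$
By the induction hypothesis for the systems on $J_0$ and $J_1$, this is at most $k\kappa^{2k-2}$, except with probability $2\sum_{a<k}Q^a\eps\leq4Q^{k-1}\eps$. Let $W'_J$ be $W_J\cdot\one[|W_J|\leq k\kappa^{2k-2}]$ minus its mean. Then
$$\E[W'_J]=0,\qquad|W'_J|\leq2k\kappa^{2k-2},\qquad\E|W_J-W'_J|\leq8\nu_JQ^{k-1}\eps.$$

For each $l\in[h]$, apply Theorem \ref{thm:main} to the system whose positions are the dyadic blocks of length $2^l$, with weights $W'_J/(2k\kappa^{2k-2})$. Summing over $l$,
$$\mu M_k(y)\leq2kh\Theta\kappa^{2k-2}(\mu+n\eps)+8n^kQ^{k-1}\eps.$$
If $\mu\geq8n^kQ^{k-1}\eps$, this gives $M_k(y)\leq4kh\Theta\kappa^{2k-2}+1\leq\kappa^{2k-1}$. The other values $y$ have total probability at most $8Nn^kQ^{k-1}\eps\leq Q^k\eps$.
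\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
As before, assume that the program is deterministic and that $n=2^h$. By \eqref{eq:kappa} it suffices to prove $L_{1,k}(f)\leq(2\kappa)^{2k}$.

First let $k\leq k_0$. We always have $M_k\leq n^k$, and $n^kQ^k\eps\leq n^k/Q\leq w^{-p}$. So Lemma \ref{lem:levels} shows that for every $[0,1]$-valued function $\varphi$ of the outcome of a system,
\begin{equation}\label{eq:low}
L_{1,k}(\varphi)\leq\E[M_k\varphi]\leq\kappa^{2k-1}\E[\varphi]+w^{-p}.
\end{equation}
Summing over the accepting leaves gives $L_{1,k}(f)\leq\kappa^{2k-1}+1\leq\kappa^{2k}$. Taking $\varphi=1$ in \eqref{eq:low} for the system on an interval $I$ also gives $\E[M_k(I)]\leq\kappa^{2k}$.

Now let $k>k_0$. Write $k=k_1+\cdots+k_r$ with $r=\lceil k/k_0\rceil$ and $1\leq k_t\leq k_0$. For every $k$-set $A$, there is a partition of $[n]$ into consecutive intervals $I_1,\ldots,I_r$ such that $|A\cap I_t|=k_t$ for all $t$. Let $\varphi$ be the indicator of a leaf. It is a function of the independent variables $Y(I_1),\ldots,Y(I_r)$, so
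$$|\widehat\varphi(A)|\leq\prod_{t=1}^r\E\big|\E[\chi_{A\cap I_t}\mid Y(I_t)]\big|.$$
The sum of this bound over the sets $A$ that fit a given partition is $\prod_t\E[M_{k_t}(I_t)]\leq\kappa^{2k}$. There are at most $n^{r-1}\leq n^{k/k_0}\leq2^k$ partitions, and $w^p\leq2^k$ leaves. Hence $L_{1,k}(f)\leq4^k\kappa^{2k}$.
\end{proof}

\subsection{Correlation with Majority}

We use the standard fact that $\sum_{|A|>t}\widehat{\Maj_n}(A)^2=O(t^{-1/2})$ for all $t\geq1$, uniformly in $n$ (see \cite[Chapter 5]{OD14}).

\begin{proof}[Proof of Corollary \ref{cor:average}]
Regard $\Maj_n$ as $\pm1$-valued, and let $f$ be the acceptance probability. The success probability is $\frac12+\E[f\cdot\Maj_n]$. Put $b=(2^wp\log n)^{Cw}$ and $t=\lfloor n/(16b^2)\rfloor$. We may assume $t\geq1$, since the statement is trivial otherwise.

We have $\widehat{\Maj_n}(\emptyset)=0$. By symmetry and Parseval's identity, $|\widehat{\Maj_n}(A)|\leq\binom nk^{-1/2}\leq(k/n)^{k/2}$ when $|A|=k$. Use Theorem \ref{thm:fourier} for the levels up to $t$, and Cauchy--Schwarz for the rest. This gives
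$$|\E[f\cdot\Maj_n]|\leq\sum_{k=1}^t\Big(b\sqrt{k/n}\Big)^k+O(t^{-1/4}).$$
The $k$-th term of the sum is at most $b\sqrt{k/n}\cdot4^{1-k}$. So the right side is $O(b/\sqrt n)+O(\sqrt b/n^{1/4})=O(b/n^{1/4})$.
\end{proof}

\section{Discussion and Open Problems}

We end with some questions that our methods leave open.

\begin{enumerate}
\item Our proofs need all passes to share one order up to reversal. This is used both in the telescoping sums \eqref{eq:telescope} and in the dyadic decomposition. For constant-width programs with an arbitrary reading sequence, the best known lower bound on the length for majority is still $\Omega(n\log n)$.

\item The exponent $1/(2w-2)$ in Theorem \ref{thm:majority} tends to zero with the width, whereas the exponent in Theorem \ref{thm:perm} does not. Is $L_{1,1}(f)\leq p^{O(1)}(\log n)^{O(w)}$, with an absolute exponent of $p$? Our induction loses a factor of $p$ for each state, because it reveals the boundaries of all the tracks.

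\item Theorem \ref{thm:majority} shows that with polylogarithmically many passes, majority needs width $\Omega(\sqrt{\log n})$. Theorem \ref{thm:perm} gives $\Omega(\log n)$ for permutation programs. Counting modulo small primes, as in the programs of Sinha and Thathachar \cite{ST97}, becomes possible at logarithmic width. It would be interesting to show that $\Omega(\log n)$ is the right bound in general.

\item For one pass and constant width, Steinberger's bound \cite{Ste13} for the coin problem has the factor $(\log n)^{w-2}$, while Theorem \ref{thm:coin} has $(\log n)^{2w-2}$. We do not know whether the smaller exponent can be combined with polynomial dependence on $p$.
\end{enumerate}

\end{document}
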